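# The rational dilation problem for compact subsets of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the compact sets $X\subset\mathbb C$ for which every operator having $X$ as a spectral set has a normal $\partial X$-dilation. This happens exactly when each nontrivial Gleason part $Q$ of $R(X)$ is a simply or doubly connected domain and $R(X)$ is weak\* dense in $H^\infty(Q)$. In all other cases there is a matrix counterexample of size at most 14. We also solve the problem for bordered Riemann surfaces, their constrained subalgebras, and the operator algebras of all higher rank numerical semigroups.

## 1. Introduction

Let $X\subset\mathbb C$ be compact, and let $R(X)$ be the uniform closure of the rational functions with poles off $X$. The set $X$ is a *spectral set* for a Hilbert space operator $T$ if $\sigma(T)\subset X$ and $\|f(T)\|\le\|f\|_X$ for all these rational functions. *Rational dilation holds on $X$* if every such $T$ has a normal dilation $N$ with $\sigma(N)\subset\partial X$, meaning that each $f(T)$ is the compression of $f(N)$. By Arveson [Ar], this says that every contractive unital representation of $R(X)$ is completely contractive. In this form the question makes sense for any function algebra.

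**Known results.** Rational dilation holds on the disc (Sz.-Nagy), whenever $R(X)$ is a Dirichlet algebra (Berger, Foias, Lebow; see [Pau]), and on the annulus (Agler [Ag1]). It fails:

- on a particular triply connected domain (Agler–Harland–Raphael [AHR]);
- on every triply connected domain with analytic boundary (Dritschel–McCullough [DM]);
- on finitely connected domains with analytic boundary, at least two holes, and hyperelliptic double (Pickering [Pi]).

Dritschel, Jury and McCullough [DJM, §1.1] predicted that hyperellipticity is unnecessary. They proved failure for the Neil algebra $\mathbb C+z^2A(\mathbb D)$. Dritschel and Undrakh [DU] extended this to $\mathbb C+BA(\mathbb D)$, for finite Blaschke products $B$ of degree at least two, and to some related algebras. The Neil algebra belongs to the semigroup $\{0,2,3,\dots\}$, and it motivated the study of higher rank numerical semigroups by Kakariadis, Katsoulis and Li [KKL].

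**New results.** Our main theorem makes no assumption on $X$. A Gleason part is *nontrivial* if it has more than one point.

**Theorem A.** *For a compact set $X\subset\mathbb C$ the following are equivalent.*

**(a)** *Rational dilation holds on $X$.*

**(b)** *If $X$ is a spectral set for a matrix $T$ of size at most $14$, then $\|F(T)\|\le\|F\|_X$ for all $F\in M_2(R(X))$.*

**(c)** *Every nontrivial Gleason part $Q$ of $R(X)$ is an open set conformally equivalent to a disc or to an annulus $\{s<|z|<1\}$ with $s>0$, and $R(X)$ is weak\* dense in $H^\infty(Q)$.*

**Corollary B.**

1. *Rational dilation fails whenever some component of $\operatorname{int}X$ has at least two holes, finitely or infinitely many.*
2. *If $\mathbb C\setminus X$ has finitely many components, rational dilation holds if and only if every component of $\operatorname{int}X$ has at most one hole.*
3. *If $\operatorname{int}X=\emptyset$, rational dilation holds if and only if $R(X)=C(X)$.*

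Let $\Sigma$ be the interior of a compact connected bordered Riemann surface. Let $A(\Sigma)$ be the algebra of functions continuous on $\overline\Sigma$ and holomorphic on $\Sigma$.

**Theorem C.** *Let $A\subset A(\Sigma)$ be a unital subalgebra containing all functions that vanish on some fixed finite effective divisor in $\Sigma$. Every contractive unital representation of $A$ is completely contractive if and only if $A=A(\Sigma)$ and $\Sigma$ is a disc or an annulus. Otherwise some finite-dimensional contractive representation is not $2$-contractive.*

**Corollary D.** *Let $S$ be a higher rank numerical semigroup. Every contractive unital representation of its operator algebra $\mathcal A(S)$ is completely contractive if and only if $S\cong\mathbb Z_+$ or $S\cong\mathbb Z_+^2$.*

**Method.** Earlier proofs construct a particular matrix inner function. We instead perturb $\operatorname{diag}(\phi_1,\phi_2)$ to first order, where $\phi_1,\phi_2$ are extremal scalar inner functions. Rational dilation turns out to force every holomorphic $\beta$ for which $\phi_1\phi_2\bar\beta$ has holomorphic boundary values to lie in $\operatorname{span}\{1,\phi_1,\phi_2,\phi_1\phi_2\}$ (§2). A dimension count then gives Theorem C (§3). For arbitrary $X$ we need an estimate independent of the connectivity (§4). With it, the same restriction produces a disc or an annulus filling the Gleason part (§§5–6).

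## 2. An obstruction to dilation

In this section $A$ is any closed unital subalgebra of the continuous functions on a compact space. Write $\rho_{\mathbb D}$ for the pseudohyperbolic distance, and put
$$\rho(z,w)=\sup_{\|f\|<1}\rho_{\mathbb D}(f(z),f(w))=\sup\{|f(w)|:\|f\|<1,\ f(z)=0\}.$$
This is a pseudometric. The *Gleason parts* are the classes of the equivalence relation $\rho<1$.

Fix a part $Q$. Let $\mathcal S_N$ be the closure of the unit ball of $M_N(A)$ under pointwise convergence on $Q$. If $W\in\mathcal S_N$ and $W(a)=0$, then $\|W(z)\|\le\rho(a,z)<1$.

Say that $A$ has property $(D_k)$ if every contractive unital representation of dimension at most $k$ is $2$-contractive. Condition (b) of Theorem A is $(D_{14})$ for $R(X)$.

The first lemma is a version of Agler's separation and realization argument [Ag2], also used in [DM, DJM].

**Lemma 2.1.** *Let $Z\subset Q$ be finite, let $a\in Z$, and assume $(D_{2|Z|})$. Let $F\in\mathcal S_2$ with $F(a)=0$. Then $(I-F)^{-1}$ can be approximated arbitrarily well on $Z$ by functions $V^*(I-U\Psi)^{-1}V$. Here $V:\mathbb C^2\to\mathbb C^N$ is an isometry, $U$ is unitary, and $\Psi\in M_N(A)$ is diagonal with $\|\Psi\|<1$ and $\Psi(a)=0$.*

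*Proof.* Let $\mathcal K\subset\mathbb D^Z$ be the closure of $\{f|_Z:\|f\|<1,\ f(a)=0\}$. Consider the convex cone of Hermitian kernels on $Z\times Z$ generated by
$$h(w)^*\bigl(1-\overline{\phi(w)}\phi(z)\bigr)h(z),\qquad \phi\in\mathcal K,\quad h:Z\to\mathbb C^{1\times2}.$$
The cone is closed, since nonzero generators have positive trace and those of trace one form a compact set.

Let $L$ be a linear functional that is nonnegative on the cone. Then $\|h\|^2=L(h(w)^*h(z))$ defines a Hilbert seminorm on a space of dimension $2|Z|$. Multiplication by $f$ is contractive if $\|f\|<1$ and $f(a)=0$. Möbius maps preserve contractions, so multiplication is a contractive representation of $A$ on the quotient Hilbert space.

Apply its $2$-contractivity to the pair of constant rows $(1,0),(0,1)$, and pass to the limit. This gives $L(I-F(w)^*F(z))\ge0$. By separation, this kernel lies in the cone:
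$$I-F(w)^*F(z)=h(w)^*\bigl(I-\Psi(w)^*\Psi(z)\bigr)h(z),$$
where $h$ is now $N\times2$ and $\Psi$ is diagonal with entries in $\mathcal K$.

Put $Y=(I-F)^{-1}$ and $k=hY$. Then
$$Y(z)+Y(w)^*-I=k(w)^*\bigl(I-\Psi(w)^*\Psi(z)\bigr)k(z).$$
Taking $w=a$ shows that $V=k(a)$ is an isometry and $Y=V^*k$. The identity now says that $k(z)-V$ and $\Psi(z)k(z)$ have the same Gram matrices. So $U\Psi k=k-V$ for some unitary $U$, and $Y=V^*(I-U\Psi)^{-1}V$ on $Z$. Finally, approximate the entries of $\Psi$ by functions in $A$. ∎

**Definition 2.2.** Let $\phi\in\mathcal S_1$ with $\phi(a)=0$, and let $T\subset Q$ be finite. We call $\phi$ *$(a,T)$-rigid at $z\in Q$* if there is a constant $C$ such that
$$\|(W(z)-\phi(z))v\|\le C\delta^{1/3},\qquad \delta=\max_{t\in T}\left|\langle(I-W(t))^{-1}v,v\rangle-\frac1{1-\phi(t)}\right|,$$
for all $N$, all $W\in M_N(A)$ with $\|W\|<1$ and $W(a)=0$, and all unit vectors $v$.

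Applying the definition to the transpose of $W$ and to $\bar v$ gives the same bound for $\|(W(z)-\phi(z))^*v\|$. For the Cayley transforms $G=(I+W)(I-W)^{-1}$ and $g=(1+\phi)/(1-\phi)$ we have
$$G-g=2(1-\phi)^{-1}(I-W)^{-1}(W-\phi).$$
So it is equivalent to bound $\|(G(z)-g(z))v\|$. Also $2\delta=\max_T|\langle Gv,v\rangle-g|$.

**Proposition 2.3.** *Assume $(D_{2|T|+6})$. Let $\phi_1,\phi_2$ be $(a,T)$-rigid at $z$ and at $a'$, with $|\phi_1(a')|<|\phi_2(a')|$. Let $\beta,\tilde\beta$ be functions on $Q$ vanishing at $a$ such that, for some $C$ and all small $\varepsilon>0$,*
$$F_\varepsilon=\frac1{1+C\varepsilon^2}\begin{pmatrix}\phi_1&-\varepsilon\tilde\beta\\ \varepsilon\beta&\phi_2\end{pmatrix}\in\mathcal S_2.\tag{2.1}$$
*Then $\beta(z)=x\phi_1(z)+y\phi_2(z)$, where $x,y$ depend only on the values of the four functions at $a'$.*

*Proof.* Apply Lemma 2.1 to $F_\varepsilon$ on $T\cup\{a,a',z\}$, with error at most $\varepsilon^2$. Put $W=U\Psi$ and $v_j=Ve_j$. The vectors $v_1,v_2$ are orthonormal.

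Say that a bounded family of matrices $B=B_\varepsilon$ *has values* $(b_1,b_2)$ if
$$\|(B-b_j)v_j\|+\|(B-b_j)^*v_j\|=O(\varepsilon^{2/3}),\qquad j=1,2.$$
This notion respects adjoints, products and bounded inverses. The diagonal entries of $(I-F_\varepsilon)^{-1}$ are $(1-\phi_j)^{-1}+O(\varepsilon^2)$. By rigidity, $W(w)$ therefore has values $(\phi_1(w),\phi_2(w))$ for $w\in\{z,a'\}$.

Write $[B]=\langle Bv_1,v_2\rangle$. Expanding $\langle(B'-b_1')v_1,(B-b_2)^*v_2\rangle$ gives
$$[BB']=b_2[B']+[B]b_1'+O(\varepsilon^{4/3}).\tag{2.2}$$
The $(2,1)$ entry of $(I-F_\varepsilon)^{-1}$ is $\varepsilon\beta/((1-\phi_1)(1-\phi_2))+O(\varepsilon^2)$. Apply (2.2) to $I-W(w)$ and its inverse, and argue likewise with the $(1,2)$ entry. We get
$$[W(w)]=\varepsilon\beta(w)+O(\varepsilon^{4/3}),\qquad [W(w)^*]=-\varepsilon\overline{\tilde\beta(w)}+O(\varepsilon^{4/3}).$$

Put $B_w=W(a')^*W(w)$ and
$$\Lambda(w)=\overline{\phi_2(a')}\beta(w)-\overline{\tilde\beta(a')}\phi_1(w),\qquad \Delta(w)=\overline{\phi_2(a')}\phi_2(w)-\overline{\phi_1(a')}\phi_1(w).$$
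By (2.2), $[B_w]=\varepsilon\Lambda(w)+O(\varepsilon^{4/3})$. But $B_w=\Psi(a')^*\Psi(w)$ is diagonal, so $B_zB_{a'}=B_{a'}B_z$. Apply (2.2) to both products, divide by $\varepsilon$, and let $\varepsilon\to0$. The result is
$$\Delta(a')\Lambda(z)=\Delta(z)\Lambda(a').$$
Since $\Delta(a')>0$ and $\phi_2(a')\ne0$, we can solve for $\beta(z)$. ∎

We will verify (2.1) by the maximum principle. At a boundary point where
$$|\phi_1|=|\phi_2|=1,\qquad \tilde\beta=\phi_1\phi_2\bar\beta,\tag{2.3}$$
the matrix in (2.1) has orthogonal columns, each of length $\sqrt{1+\varepsilon^2|\beta|^2}$.

## 3. Bordered surfaces and numerical semigroups

*Proof of Theorem C.* The positive cases are the theorems of Sz.-Nagy and Agler. In every other case
$$\ell=b_1(\Sigma)+2\dim\bigl(A(\Sigma)/A\bigr)\ge2.$$
We assume $(D_k)$ for all $k$ and derive a contradiction.

**The constraints.** Membership in $A$ means that the jet along the given divisor lies in a unital subalgebra of a finite-dimensional algebra. This condition is preserved by taking inverses.

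Fix $a\in\Sigma$, with harmonic measure $\omega$. For a real measure $\tau$ on $\partial\Sigma$, let $u_\tau$ be its Poisson integral, normalized by $u_\omega=1$. We want $u_\tau=\operatorname{Re}h_\tau$, where $h_\tau$ is holomorphic, is real at $a$, and satisfies the jet condition.

This imposes $b_1(\Sigma)$ period conditions and $2\dim(A(\Sigma)/A)$ real jet conditions. They are independent, because jets of holomorphic functions and conjugate periods of harmonic functions can be prescribed freely. So they say that $\tau\perp\mathcal R$, where $\mathcal R$ is an $\ell$-dimensional space of smooth real functions on $\partial\Sigma$. For such $\tau$ we have $h_\tau(z)=\int k_z\,d\tau$ with a smooth kernel $k_z$.

For $r\in\mathcal R$, the measure $r\omega$ is real and annihilates $A$. By the F. and M. Riesz theorem and reflection, it extends to a meromorphic differential on the double of $\Sigma$. Hence every nonzero $r\in\mathcal R$ has only finitely many zeros.

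**Inner functions.** As in [AHR, DM, DU], we use atomic measures. Let $\gamma:\partial\Sigma\to\mathcal R^*$ be evaluation. Since $\omega\perp\mathcal R$, the origin is interior to the convex hull of finitely many points $\gamma(\zeta)$. After a small perturbation, any $\ell$ of these points are linearly independent. By Carathéodory's theorem, some $\ell+1$ of them are the vertices of a simplex with $0$ in its interior.

We obtain a probability measure $\sigma\perp\mathcal R$ with $\ell+1$ atoms. The function $\phi=(h_\sigma-1)/(h_\sigma+1)$ belongs to $A$, is holomorphic across $\partial\Sigma$, is unimodular there, and vanishes at $a$. The zeros of $1-\phi$ in $\overline\Sigma$ are simple and are exactly the atoms of $\sigma$.

**Rigidity.** Fix $z\in\Sigma$. By affine independence, there are $c\in\mathbb C$ and $r\in\mathcal R+i\mathcal R$ such that $k_z-c-r$ vanishes at the atoms. Then $c=h_\sigma(z)$ and $|k_z-c-r|\le C|1-\phi|$.

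Let $G$ be as after Definition 2.2, and put $P=\operatorname{Re}G\ge0$. Then $\int P\,d\omega=I$ and
$$G(z)-h_\sigma(z)=\int(k_z-c-r)P\,d\omega.$$
Fix a regular value $t\in(0,1)$ of $\phi$. By Cauchy–Schwarz,
$$\|(G(z)-h_\sigma(z))v\|^2\le C'\int\langle Pv,v\rangle\,d\nu,\qquad \nu=\left|\frac{1-\phi}{1-t\phi}\right|^2\omega=\frac{-(1-\phi)^2}{(\phi-t)(1-t\phi)}\,\omega.$$
The differential $\nu$ has simple poles in $\Sigma$, at $T=\{a\}\cup\phi^{-1}(t)$. So $\int f\,d\nu=\sum_{s\in T}c_sf(s)$ for $f\in A$.

This formula also holds for $f=h_\sigma$, whose boundary poles are cancelled by the zeros of $\nu$. In that case the integral is purely imaginary. Therefore
$$\int\langle Pv,v\rangle\,d\nu=\operatorname{Re}\sum_{s\in T}c_s\bigl(\langle G(s)v,v\rangle-h_\sigma(s)\bigr)=O(\delta).$$
Since $\delta$ is bounded, $\phi$ is $(a,T)$-rigid at every point of $\Sigma$.

**The count.** Put $\phi_1=\phi$. Move the atoms slightly, to a disjoint set on which $\phi_1$ is not constant, and construct $\phi_2$ from the new atoms. It is not a constant multiple of $\phi_1$. After relabelling if necessary, $|\phi_1(a')|<|\phi_2(a')|$ for some $a'\in\Sigma$.

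Consider the real measures $\tau$ on the $2\ell+2$ atoms that annihilate $\mathcal R$ and $1$. They form a space of dimension at least $\ell+1$. For each of them,
$$\beta=(1-\phi_1)(1-\phi_2)h_\tau$$
belongs to $A$, vanishes at $a$, and satisfies (2.3) with $\tilde\beta=-\beta$. By Proposition 2.3, $\beta\in\operatorname{span}\{\phi_1,\phi_2\}$.

The functions $h_\tau$ are imaginary on the boundary, so for them real linear independence implies complex linear independence. Thus $\ell+1\le2$, a contradiction. ∎

*Proof of Corollary D.* By [KKL, Propositions 2.1 and 3.4], we may assume that $S\subset\mathbb Z_+^d$ meets each axis in a numerical semigroup $S_i$, and that $\mathcal A(S)$ is the closed span of $\{z^s:s\in S\}$ in $A(\mathbb D^d)$.

Restriction to the $i$th axis is a completely contractive retraction of $\mathcal A(S)$ onto its subalgebra $\mathcal A(S_i)$. So the dilation property passes to $\mathcal A(S_i)$. Theorem C then forces $S_i=\mathbb Z_+$ for all $i$, that is, $S=\mathbb Z_+^d$. For this semigroup the property holds if $d\le2$ [An] and fails if $d\ge3$ [Par]. ∎

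## 4. An estimate independent of the connectivity

Let $\Omega$ be a bounded domain whose boundary consists of $m$ disjoint analytic Jordan curves. Let $\rho_\Omega$ be the distance defined by $H^\infty(\Omega)$. Fix $c\ne d$ in $\Omega$ and put $r=\rho_\Omega(c,d)$. The following lemma is classical [Ah, Gar]; we recall the argument.

**Lemma 4.1.** *There are functions $\psi,\Phi$ with the following properties.*

- *$\psi$ is holomorphic near $\overline\Omega$, maps each boundary curve bijectively onto the unit circle, and satisfies $\psi(c)=0$ and $\psi(d)=r$.*
- *$\Phi$ is meromorphic near $\overline\Omega$ and has no zeros there. Its poles are simple and are exactly $c$ and $d$, with residue $1$ at $d$.*
- *The measure $d\mu=\psi\Phi\,dz/(2\pi i)$ is positive on $\partial\Omega$.*

*Proof.* Duality for the problem defining $r$ gives an extremal $\psi$, unimodular on the boundary, and a dual extremal $\Phi$ with at most simple poles at $c,d$, residue $1$ at $d$, and $\mu\ge0$. Both continue across the boundary by reflection.

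The differential $\psi\Phi\,dz$ extends to the double, which has genus $m-1$, with two simple poles. So it has $2m-2$ zeros, placed symmetrically. On the other hand, $\psi$ has degree at least one on each boundary curve. So $\psi$ has at least $m$ zeros in $\Omega$, and at most one of them is cancelled by a pole of $\Phi$. Equality must hold throughout, which gives the assertions. ∎

Let $H=H^2(\Omega)\subset L^2(\mu)$, and let $P$ be the orthogonal projection onto $H$. For $f\in H$, the residue theorem gives
$$\int f\,d\mu=rf(d),\qquad \int f\bar\psi\,d\mu=f(d)-(1-r^2)f(c),\tag{4.1}$$
$$f(z)\Phi(z)=\int\frac{f(\zeta)\overline{\psi(\zeta)}}{\zeta-z}\,d\mu(\zeta)+\frac{f(d)}{z-d}-\frac{(1-r^2)f(c)}{z-c}.\tag{4.2}$$
Here the residue at $c$ is found from $\int\bar\psi\,d\mu=\overline{\int\psi\,d\mu}=r^2$. Moreover, $\psi\bar k\perp H$ if and only if $k\Phi\in H$. Since $\Phi$ has no zeros,
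$$H^\perp=\{\psi\bar k:k\in H,\ k(c)=k(d)=0\}.\tag{4.3}$$

Now assume $r\le1/10$. Let $E\subset\Omega$ be a nonempty compact set on which $\rho_\Omega(c,\cdot)\le1/10$. Call $u$ *admissible* if it is continuous on $\overline\Omega$ and holomorphic near each point of $\overline\Omega\setminus E$.

**Lemma 4.2.** *There is an absolute constant $C$ such that $\|P(\psi\bar u)\|_\infty\le C\|u\|_\infty$ for all admissible $u$. The norms are taken over $\overline\Omega$.*

*Proof.* We first prove a maximum principle: if $t$ is admissible and $t=\psi\bar t$ on $\partial\Omega$, then
$$\|t\|_\infty\le\tfrac{20}{9}\sup_E|t|.\tag{4.4}$$

Suppose such a $t$ has no zero on $E$. Then it has finitely many zeros, say $N_0$ in $\Omega$ and $N_1$ on $\partial\Omega$, counted with multiplicity. Along the boundary, away from the zeros, $d\arg t=\frac12d\arg\psi$. Since $t$ is continuous and is holomorphic near each zero, the argument principle gives
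$$N_0+\tfrac12N_1=\tfrac m2.$$
Each boundary curve contains a zero, since otherwise $t$ would have winding number $1/2$ on it. Hence $N_0=0$.

Now take a general $t$ and a point $z\in\Omega$. Since $|\psi(z)|<1$, there is $\alpha\in\mathbb C$ with $t(z)=\alpha+\bar\alpha\psi(z)$. By the preceding paragraph, $t-\alpha-\bar\alpha\psi$ vanishes somewhere on $E$. So $\frac9{10}|\alpha|\le\sup_E|t|$, and (4.4) follows.

Put $K=P(\psi\bar u)$. By (4.3), $K=\psi\bar s$ on the boundary, where $s=u+k$ and $k\in H$. By reflection, $s$ and $K$ continue across the boundary. For $\lambda\in\{1,i\}$, put
$$t_\lambda=\lambda s+\bar\lambda K-\alpha-\bar\alpha\psi,$$
with $\alpha$ chosen so that $t_\lambda(c)=0$. Then $t_\lambda=\psi\bar t_\lambda$ on the boundary.

The function $h=t_\lambda-\lambda u$ is holomorphic, so $|h-h(c)|\le\frac15\|h\|_\infty$ on $E$. Hence
$$\sup_E|t_\lambda|\le2\|u\|_\infty+\tfrac15\bigl(\|t_\lambda\|_\infty+\|u\|_\infty\bigr).$$
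With (4.4) this gives $\|t_\lambda\|_\infty\le9\|u\|_\infty$.

Finally, $K=\frac12(t_1+it_i)+x+y\psi$ for some constants $x,y$. With respect to the probability measure $\mu/r$, we have $\|K\|_2\le\|u\|_\infty$, and $1,\psi$ are unit vectors with inner product $r\le1/10$. So $|x|+|y|\le C\|u\|_\infty$. ∎

## 5. Extremal functions for $R(X)$

Let $A=R(X)$ and let $Q$ be a nontrivial part. "Density" and "a.e." refer to area measure $dA$. We use three standard facts. The first two are due to Browder [Br].

1. Every $\rho$-ball centred at $z\in Q$ has density one at $z$.
2. For a compactly supported measure $\nu$, put $\hat\nu(z)=\int(\zeta-z)^{-1}d\nu(\zeta)$. Then $(c-z)\hat\nu(z)\to\nu(\{c\})$ as $z\to c$ through a set of density one at $c$.
3. The map $\nu\mapsto\hat\nu$ takes weak\* convergent sequences of measures on a fixed compact set to sequences converging in $L^1_{\rm loc}$.

By fact 1, $(Q,\rho)$ is separable. So every bounded sequence in $R(X)$ has a subsequence that converges pointwise on $Q$.

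Choose compact neighbourhoods $X_n\downarrow X$, each bounded by finitely many disjoint analytic curves. By Runge's theorem, a holomorphic function on one component of $\operatorname{int}X_n$, extended by zero, belongs to $R(X)$. In particular, $Q$ lies in a single component $\Omega_n$, and $\rho_{\Omega_n}\le\rho$ on $Q$. A rational function with $\|f\|_X<1$ has modulus less than $1$ on $X_n$ for large $n$. So $\rho_{\Omega_n}\to\rho$ on $Q$.

Fix $c,d\in Q$ with $0<r=\rho(c,d)\le1/10$. Let $\psi_n,\Phi_n,\mu_n,r_n$ be given by Lemma 4.1 on $\Omega_n$. Pass to a subsequence along which $\psi_n\to\psi$ on $Q$ and $\bar\psi_n\mu_n\to\nu$ weak\*. Then $\|\nu\|\le r$. By (4.2) and fact 3, after a further subsequence,
$$\Phi_n\to\Phi=\hat\nu+\frac1{z-d}-\frac{1-r^2}{z-c}\qquad\text{in }L^1(X)\text{ and a.e.}$$
Define
$$\mathcal G=\Bigl\{z\in Q\setminus\{c,d\}:\ \Phi_n(z)\to\Phi(z)\ne0,\ \ \liminf_n\int|\zeta-z|^{-3/2}d\mu_n(\zeta)<\infty\Bigr\}.$$
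The last condition holds a.e., by Fubini and Fatou. The atoms of $\nu$ have mass at most $1/10$, so they cannot cancel either pole. By facts 1 and 2, **$\mathcal G$ has density one at both $c$ and $d$.**

We call $(\psi_n,\Phi_n,\mu_n,\psi,\Phi,\mathcal G)$ an *extremal system* for $(c,d)$.

**Lemma 5.1.** *For each $a\in\mathcal G$ there is an automorphism $M$ of $\mathbb D$ such that $M\circ\psi$ vanishes at $a$ and is $(a,\{c,d\})$-rigid at every point of $\mathcal G$.*

*Proof.* We first show that $\psi$ is $(c,\{d\})$-rigid at each $z\in\mathcal G$. We may take $W$ rational, so that $\|W\|\le1$ on $\overline\Omega_n$ for large $n$. Since $\|W(d)\|\le r$,
$$r-\operatorname{Re}\langle W(d)v,v\rangle\le\sum_{k\ge1}\bigl(r^k-\operatorname{Re}\langle W(d)^kv,v\rangle\bigr)\le\delta.$$
Put $f_n=(W-\psi_n)v$. By (4.1),
$$\int\|f_n\|^2d\mu_n\le2r_n-2\operatorname{Re}\langle W(d)v,v\rangle\le2\delta.$$
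Since $\|f_n\|\le2$, we get $\int\|f_n\|^3d\mu_n\le4\delta$. Also $f_n(c)=0$ and $f_n(d)=\int f_n\bar\psi_n\,d\mu_n$. So (4.2) and Hölder's inequality give
$$|\Phi_n(z)|\,\|f_n(z)\|\le(4\delta)^{1/3}\left[\Bigl(\int|\zeta-z|^{-3/2}d\mu_n\Bigr)^{2/3}+\frac1{|z-d|}\right].$$
Taking the lower limit proves the claim.

We now change the base point. Put $g=(1+\psi)/(1-\psi)$, and choose $x>0$ and $y\in\mathbb R$ with $xg(a)+iy=1$. Define $M$ by requiring that $M\circ\psi$ have Cayley transform $xg+iy$.

Let $G$ be the Cayley transform of some $W$ with $\|W\|<1$ and $W(a)=0$, and suppose $\langle Gv,v\rangle=xg+iy+O(\delta)$ at $c$ and $d$. Write $G(c)=B+iJ$ with $B,J$ Hermitian. Then $B>0$, and $B$, $B^{-1}$, $J$ are bounded in terms of $\rho(a,c)$. Put
$$G'=B^{-1/2}(G-iJ)B^{-1/2},\qquad v'=B^{1/2}v/\|B^{1/2}v\|.$$
Then $\operatorname{Re}G'>0$ on $X$, $G'(c)=I$, and $\langle G'(d)v',v'\rangle=g(d)+O(\delta)$. The first part, with its adjoint version, gives for $z\in\mathcal G$
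$$(G(z)-iJ)v=g(z)Bv+O(\delta^{1/3}),\qquad (G(z)^*+iJ)v=\overline{g(z)}Bv+O(\delta^{1/3}).$$
Take $z=a$, where $G(a)=I$. Adding and subtracting the two equations gives $Bv=xv+O(\delta^{1/3})$ and $Jv=yv+O(\delta^{1/3})$. Hence $G(z)v=(xg(z)+iy)v+O(\delta^{1/3})$. ∎

## 6. Proof that (b) implies (c)

Assume (b), and let $Q$ be a nontrivial part.

### Step 1. Two extremal functions

Take an extremal system, with subscript $1$, for some pair $(c_1,d_1)$. Let $E_1$ consist of the points of $\mathcal G_1\cap\{\rho(c_1,\cdot)\le1/20\}$ at which this set has density one. Then $E_1$ has positive area. There are two cases.

**Case I:** $\rho_{\mathbb D}(\psi_1(z),\psi_1(w))=\rho(z,w)$ for all $z,w\in E_1$. Let the second extremal system be a copy of the first.

**Case II:** $\rho_{\mathbb D}(\psi_1(c_2),\psi_1(d_2))<\rho(c_2,d_2)$ for some $c_2,d_2\in E_1$. Passing to a further subsequence, take a second extremal system for $(c_2,d_2)$. The set $E_1\cap\mathcal G_2$ has density one at $c_2$ and $d_2$. By fact 1, it contains points $a,a'$ so $\rho$-close to $c_2,d_2$ that
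$$\rho_{\mathbb D}(\psi_1(a),\psi_1(a'))<\rho_{\mathbb D}(\psi_2(a),\psi_2(a')).\tag{6.1}$$

In either case, fix a compact set $E\subset E_1\cap\mathcal G_2$ of positive area. On $E$ we have $|\psi_{j,n}|\le\rho(c_j,\cdot)\le1/10$ for $j=1,2$. Put
$$\mathcal V=\operatorname{span}\{1,\psi_1,\psi_2,\psi_1\psi_2\}|_E.$$

### Step 2. The consequence of dilation

**Claim.** *Let $\beta_n,\tilde\beta_n\in H^\infty(\Omega_n)$ be uniformly bounded, with $\tilde\beta_n=\psi_{1,n}\psi_{2,n}\bar\beta_n$ on $\partial\Omega_n$. If $\beta_n\to\beta$ on $Q$, then $\beta|_E\in\mathcal V$.*

After passing to a subsequence, we may assume that $\tilde\beta_n\to\tilde\beta$ on $Q$.

*Case II.* Take $M_j$ from Lemma 5.1, and put $\phi_{j,n}=M_j\circ\psi_{j,n}$ and $\phi_j=M_j\circ\psi_j$. Divide $\beta_n$ and $\tilde\beta_n$ by
$$\bigl(1-\overline{\psi_1(a)}\psi_{1,n}\bigr)\bigl(1-\overline{\psi_2(a)}\psi_{2,n}\bigr),$$
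and multiply $\tilde\beta_n$ by a suitable unimodular constant. This turns both the hypothesis and the conclusion into the same statements with $\phi$ in place of $\psi$.

Subtracting $\beta(a)+\overline{\tilde\beta(a)}\phi_{1,n}\phi_{2,n}$ from $\beta_n$, and changing $\tilde\beta_n$ accordingly, we may assume $\beta(a)=\tilde\beta(a)=0$. Now (2.3) holds on $\partial\Omega_n$, so (2.1) holds in the limit. By (6.1), $|\phi_1(a')|<|\phi_2(a')|$. Apply Proposition 2.3 at each $z\in E$, with $T=\{c_1,d_1,c_2,d_2\}$. It requires only $(D_{14})$, and it gives the claim.

*Case I.* Write $\psi=\psi_1$. By linearity we may assume $\tilde\beta_n=-\beta_n$. Then $\operatorname{Re}(\beta_n\bar\psi_n)=0$ on the boundary. So
$$f_\varepsilon=\frac{\psi+\varepsilon\beta}{1+C\varepsilon^2}\in\mathcal S_1$$
for real $\varepsilon$ of either sign. For $z,w\in E$, the distance $\rho_{\mathbb D}(f_\varepsilon(z),f_\varepsilon(w))$ is therefore largest at $\varepsilon=0$. Thus the vectors $\beta(z)$, placed at the points $\psi(z)$, preserve all hyperbolic distances in $\psi(E)$ to first order.

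For $z,w\in E$ we have
$$|z-w|\le\operatorname{diam}(X)\,\rho(z,w)\le C|\psi(z)-\psi(w)|.$$
So $E$ is a Lipschitz image of $\psi(E)$, and $\psi(E)$ is not contained in a geodesic. Choose three points of $\psi(E)$ that do not lie on one geodesic.

The infinitesimal isometries of $\mathbb D$ are the vector fields $x+iy\lambda-\bar x\lambda^2$, with $x\in\mathbb C$ and $y\in\mathbb R$. Subtract the one that agrees with our field at the first two chosen points. The difference vanishes at every point of $\psi(E)$ off the geodesic through these two, because there it is orthogonal to two independent directions. In particular it vanishes at the third point. Repeating the argument with the first and third points shows that it vanishes on all of $\psi(E)$. So $\beta$ is a quadratic polynomial in $\psi$ on $E$. This proves the claim.

### Step 3. An expansion of rank two

**Claim.** *For each rational $f$ with poles off $X$, there are holomorphic functions $\xi_f,\eta_f$ on $\mathbb D$ such that*
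$$f=\xi_f(\psi_2)+\psi_1\,\eta_f(\psi_2)\qquad\text{a.e. on }E.\tag{6.2}$$

Let $H_n=H^2(\Omega_n)\subset L^2(\mu_{1,n})$, with orthogonal projection $P_n$. Multiplication by $\psi_{2,n}$ is an isometry of $H_n$. Put
$$\mathcal M_n=H_n\ominus\psi_{2,n}H_n.$$
Define $J_n:H_n\to L^1(E)$ by $J_nh=\Phi_{1,n}h|_E$. By (4.1), (4.2) and fact 3, the operators $J_n$ are uniformly bounded, and $(J_nh_n)$ is precompact whenever $\|h_n\|_2$ is bounded.

Let $w\in L^\infty(E)$ annihilate $\Phi_1\mathcal V$. By (4.1) and (4.2),
$$\int_Ew\,J_nh\,dA=\langle h,\psi_{1,n}\bar u_n\rangle,\qquad u_n(\zeta)=\int_E\frac{w(z)}{\zeta-z}\,dA(z)+x_n+y_n\psi_{1,n}(\zeta),$$
with bounded constants $x_n,y_n$. The functions $u_n$ and $\psi_{2,n}u_n$ are admissible and uniformly bounded. The projection of $\psi_{1,n}\bar u_n$ onto $\mathcal M_n$ is
$$\beta_n=P_n(\psi_{1,n}\bar u_n)-\psi_{2,n}P_n\bigl(\psi_{1,n}\overline{\psi_{2,n}u_n}\bigr).$$
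By Lemma 4.2, $\sup_n\|\beta_n\|_\infty<\infty$. Since $\bar\psi_{2,n}\beta_n\perp H_n$, (4.3) shows that $\psi_{1,n}\psi_{2,n}\bar\beta_n\in H_n$.

So Step 2 applies to every pointwise convergent subsequence of $(\beta_n)$. It follows that
$$\|\beta_n\|_2^2=\int_Ew\,\Phi_{1,n}\beta_n\,dA\longrightarrow0.$$
Hence $\int_Ew\,J_nm_n\,dA=\langle m_n,\beta_n\rangle\to0$ for every norm-bounded sequence $m_n\in\mathcal M_n$. Since $w$ was arbitrary, every limit point of $(J_nm_n)$ lies in $\Phi_1\mathcal V$.

For large $n$ we have $f\in H_n$. For each $N$, the Wold decomposition gives
$$f=\sum_{k<N}\psi_{2,n}^k\,m_{k,n}+\psi_{2,n}^N\,f_{N,n},\qquad m_{k,n}\in\mathcal M_n,\quad f_{N,n}\in H_n,$$
with all $L^2$ norms bounded by a constant depending only on $f$. Along a diagonal subsequence, $J_nm_{k,n}\to\Phi_1v_k$ with $v_k\in\mathcal V$. Then
$$\|\Phi_1v_k\|_{L^1(E)}\le C,\qquad \Bigl\|\Phi_1\Bigl(f-\sum_{k<N}\psi_2^kv_k\Bigr)\Bigr\|_{L^1(E)}\le C\,10^{-N}.$$
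Recall that $\Phi_1\ne0$ on $E$ and that $\mathcal V$ is finite-dimensional. So each $v_k$ is a.e. a combination of $1,\psi_1,\psi_2,\psi_1\psi_2$ with coefficients bounded independently of $k$. Collecting terms gives (6.2), with power series converging in $\mathbb D$.

### Step 4. A disc or an annulus inside $Q$

The three pairs $(\xi_f,\eta_f)$ for $f=1,z,z^2$ are linearly dependent over the ring of holomorphic functions on $\mathbb D$. So there are holomorphic $p_0,p_1,p_2$, which we may take without common zeros, such that
$$p_0(\psi_2(z))+p_1(\psi_2(z))\,z+p_2(\psi_2(z))\,z^2=0\qquad\text{for a.e. }z\in E.$$
The analytic curve $p_0(\lambda)+p_1(\lambda)z+p_2(\lambda)z^2=0$ in $\mathbb D\times\widehat{\mathbb C}$ is proper over $\mathbb D$, with at most two points in each fibre. One of its irreducible components contains $(\psi_2(z),z)$ for all $z$ in a set $E'\subset E$ of positive area.

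Let $(\pi,\varphi):Y\to\mathbb D\times\widehat{\mathbb C}$ be the normalization of this component. Then $Y$ is a connected Riemann surface, $\pi$ is proper of degree $k\le2$, and $\varphi$ is nonconstant. The pair $(\pi,\varphi)$ is injective off a discrete set. A meromorphic function on $Y$ that vanishes at the lifts of almost all points of $E'$ has uncountably many zeros, so it vanishes identically.

It follows that there is a meromorphic function $\chi$ on $Y$ such that
$$f\circ\varphi=\xi_f\circ\pi+\chi\cdot(\eta_f\circ\pi)$$
for all rational $f$ with poles off $X$. Indeed, if every $\eta_f$ is zero, take $\chi=0$. Otherwise define $\chi$ by this equation for one $f$ with $\eta_f\not\equiv0$. Then $\chi=\psi_1(z)$ at the lift of a.e. $z\in E'$, and (6.2) gives the equation for all other $f$.

Take $f=z$, and $f=1/(z-\lambda)$ with $\lambda\notin X$. We see that $\varphi$ takes values in $X$ away from the poles of $\chi$, and hence everywhere. So $U=\varphi(Y)$ is a connected open subset of $X$. It meets $Q$, so $U\subset Q$.

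The function $\psi_2$ is holomorphic on $U$, and $\psi_2\circ\varphi=\pi$ by the identity theorem. So $\varphi$ is injective off a discrete set. Being an open map, it is injective. We conclude that
$$\psi_2:U\to\mathbb D\ \text{ is proper of degree }k\le2.$$
Since $U$ is planar, the Riemann–Hurwitz formula, applied over smaller discs, allows at most two branch points. Hence $U$ is conformally a disc or a nondegenerate annulus.

### Step 5. The domain $U$ is all of $Q$

For $\lambda\in\mathbb D$, put
$$\Pi(z,\lambda)=\prod_{\zeta\in U,\ \psi_2(\zeta)=\lambda}(z-\zeta),$$
counting multiplicities. This is a monic polynomial in $z$ of degree $k$, with bounded holomorphic coefficients. Let $K=\{z\in U:|\psi_2(z)|\le1/2\}$, a compact set.

Fix $0<t<1$, and put $p_n(z)=\Pi(z,t\psi_{2,n}(z))$ on $\overline\Omega_n$. Every zero of $p_n$ lies in $U$ and satisfies $\psi_2(z)=t\psi_{2,n}(z)$. So it lies in the compact set $\{z\in U:|\psi_2|\le t\}$, where $\psi_{2,n}\to\psi_2$ uniformly. Hence all zeros of $p_n$ lie in $K$ when $n$ is large.

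Deforming $t$ to $0$ shows that $p_n$ has the same winding number as $\Pi(\cdot,0)$ on each boundary curve of $\Omega_n$. So $p_n$ has exactly $k$ zeros. Let $q_n$ be the monic polynomial with these zeros. Then $p_n/q_n$ has no zeros and has winding number zero on each boundary curve, so it has a holomorphic logarithm.

By the maximum principle, $|p_n/q_n|<C_0$ for large $n$, with $C_0$ independent of $n$ and $t$. Thus $\log(C_0q_n/p_n)$ is holomorphic on $\Omega_n$ with positive real part.

Suppose there is a point $z_1\in Q\setminus U$, and fix $z_0\in U\setminus K$. The definition of $\rho$ gives the Harnack inequality
$$\log\frac{C_0|q_n(z_0)|}{|p_n(z_0)|}\le\frac{1+\rho(z_0,z_1)}{1-\rho(z_0,z_1)}\,\log\frac{C_0|q_n(z_1)|}{|p_n(z_1)|}.$$
Let $n\to\infty$ and then $t\to1$. The left side tends to infinity, because $\Pi(z_0,\psi_2(z_0))=0$. The right side stays bounded, because $\Pi(z_1,\psi_2(z_1))\ne0$. This contradiction shows that $Q=U$.

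### Step 6. Weak\* density

Let $\mathcal B$ be the weak\* closure of $R(X)$ in $H^\infty(Q)$. It is an algebra containing $\psi_1$ and $H^\infty(\mathbb D)\circ\psi_2$. If $k=1$, we are done. This covers Case I, where (6.2) expresses $z$ as a function of $\psi_2$.

Suppose $k=2$, so that we are in Case II. The claim of Step 2 is symmetric in the two indices, and so are the properties of $E$ used in Steps 3–5. Exchanging the indices shows that $\psi_1:Q\to\mathbb D$ is proper too.

Let $\iota$ be the involution of $Q$ that exchanges the sheets of $\psi_2$. By the identity theorem, (6.2) holds on $Q$. For $f=z$ it gives
$$z-\iota(z)=(\psi_1-\psi_1\circ\iota)\,\eta_z(\psi_2).$$
So $\psi_1-\psi_1\circ\iota$ vanishes only at fixed points of $\iota$, and only to first order.

Identify $Q$ with a round disc or annulus. Then $\psi_1,\psi_2,\iota$ continue across the boundary. Let $h$ be holomorphic on the closed disc or annulus. We can write
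$$h=\xi(\psi_2)+\psi_1\eta(\psi_2),\qquad \eta(\psi_2)=\frac{h-h\circ\iota}{\psi_1-\psi_1\circ\iota},$$
where $\xi,\eta$ are holomorphic on $\mathbb D$ and meromorphic near $\overline{\mathbb D}$.

Choose a polynomial $q$, with all its zeros on the unit circle, such that $q\xi$ and $q\eta$ are bounded. Then $h\,q(\psi_2)/q(s\psi_2)\in\mathcal B$ for $0<s<1$. These functions converge boundedly to $h$ as $s\to1$, so $h\in\mathcal B$. Such $h$ are weak\* dense in $H^\infty(Q)$. This proves (c). ∎

## 7. Completion of the proofs

The implication (a)$\Rightarrow$(b) is immediate.

For (c)$\Rightarrow$(a) we use the known structure of the bidual of $R(X)$. For a nontrivial part $Q$, let $R^\infty(Q)$ be the weak\* closure of $R(X)$ in $L^\infty(Q,dA)$.

> As a dual Banach algebra, $R(X)^{**}$ is isometrically the $\ell^\infty$-direct sum of a commutative von Neumann algebra and the algebras $R^\infty(Q)$, one for each nontrivial part. The $Q$-component of $f\in R(X)$ is $f|_Q$.

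The splitting comes from the abstract F. and M. Riesz theorem and Wilken's theorem [Gam]. Davie's theorem [Da] identifies the summands. See [CG] and [Co, Chapters V–VI].

Assume (c), so that $R^\infty(Q)=H^\infty(Q)$ for each $Q$. A contractive unital representation of $R(X)$ extends to a weak\* continuous contractive representation of the bidual. The units of the summands go to contractive idempotents. These are mutually orthogonal projections with sum $I$, and they reduce the representation. So we can treat the summands separately.

On the von Neumann summand, a contractive unital representation is a $*$-representation, and so it is completely contractive.

For the other summands, identify $H^\infty(Q)$ with $H^\infty(\Sigma)$, where $\Sigma$ is a round disc or annulus. By the theorems of Sz.-Nagy and Agler, the representation is completely contractive on $A(\Sigma)$. Each element of $M_N(H^\infty(\Sigma))$ is the weak\* limit of its Fejér means, which lie in $M_N(A(\Sigma))$ and have no larger norm. So the representation is completely contractive on $H^\infty(\Sigma)$.

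The original representation is therefore completely contractive, and Arveson's theorem gives (a). This proves Theorem A. ∎

*Proof of Corollary B.* Each component of $\operatorname{int}X$ lies in a nontrivial part, and under (c) it equals that part. This gives (1).

If $\mathbb C\setminus X$ has finitely many components, the nontrivial parts are the components of $\operatorname{int}X$, and $R(X)$ is pointwise boundedly dense in $H^\infty(\operatorname{int}X)$; see [AS] and [Gam, Chapter VI]. This gives (2).

If $\operatorname{int}X=\emptyset$, then (c) says that all parts are trivial. By the theorems of Bishop and Wilken [Gam], this is equivalent to $R(X)=C(X)$. This gives (3). ∎
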